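\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hei}{\mathbb H^1}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title[Optimal exponents in the Heisenberg group]{The optimal order of H\"older continuity and higher integrability for quasiconformal mappings in the first Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to absolute constants, the best H\"older exponent and the best gain of integrability for $K$-quasiconformal mappings in the Heisenberg group $\Hei$. For large $K$ both have order $K^{-1/3}$. Hence the radial stretch maps, which give $K^{-1/4}$, are not extremal. The examples come from a Heisenberg version of the approximation theorem of Sullivan and Tukia--V\"ais\"al\"a: every orientation-preserving uniform homeomorphism between manifolds uniformly modelled on $\Hei$ is close to a bi-Lipschitz one. Applications include a lower bound for the constant in the Koebe distortion theorem and a criterion for the quasiconformal equivalence of domains.
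\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Quasiconformal mappings are more regular than their definition requires: they are H\"older continuous, and their derivatives are integrable beyond the natural exponent. In the plane both exponents are known exactly, see \cite{As}.

\begin{thm}[Morrey, Astala]
A $K$-quasiconformal map between planar domains is locally $1/K$-H\"older continuous and belongs to $W^{1,p}_{loc}$ whenever $1-2/p<1/K$. The radial stretch $z|z|^{1/K-1}$ shows that both bounds are sharp.
\end{thm}

A.~Kor\'anyi and H.~M.~Reimann \cite{KR} established H\"older continuity and higher integrability in the Heisenberg group $\Hei$. Much of the later theory rests on these results. For instance, higher integrability underlies the Koebe theorem of T.~Adamowicz, K.~F\"assler and B.~Warhurst \cite{AFW}, and it sets the range of exponents in their comparison of the average derivative with the horizontal differential. The goal of this paper is to find how the two exponents depend on the distortion. As in \cite{AFW}, the distortion $K$ is normalized by $\|D_Hf\|^4\le KJ_f$.

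\begin{definition}
Let $\alpha(K)$ be the supremum of all $\alpha$ such that every $K$-quasiconformal map between domains in $\Hei$ is locally $\alpha$-H\"older continuous. Let $p(K)$ be the supremum of all $p$ such that $\|D_Hf\|\in L^p_{loc}$ for every such map $f$.
\end{definition}

Capacity estimates give $\alpha(K)\ge K^{-1/3}$, see \cite{BHT}. The radial stretch maps of Z.~Balogh, K.~F\"assler and I.~Platis \cite{BFP} give $\alpha(K)\le K^{-1/4}$ and $1-4/p(K)\le K^{-1/4}$. In Euclidean space the two corresponding H\"older bounds coincide. In $\Hei$ they do not, and the stretch maps have been the natural candidates for the extremals; see the discussion in \cite{BFP,Pl}. Our main theorem shows that the capacity bound has the correct order for both problems.

\begin{thm}\label{t:main}
There are absolute constants $0<c<C<\infty$ such that
\[
cK^{-1/3}\le 1-\frac4{p(K)}\le\alpha(K)\le CK^{-1/3}\qquad\text{for all }K\ge1.
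\]
\end{thm}

Thus the stretch maps are extremal for neither problem when $K$ is large. We do not determine the exact exponents for a given $K$.

\smallskip
\noindent\textbf{Proof and applications of the main result.}
The difficult inequality is the last one, because few methods are available for constructing quasiconformal maps in $\Hei$, cf.\ \cite{DPT}. We develop one that requires only a homeomorphism as input.

Call a length space $M$ an \emph{$L$-manifold} if for each $p\in M$ there is an $L$-bi-Lipschitz homeomorphism $\varphi_p$ of the unit ball of $\Hei$ onto an open set containing $B(p,1/L)$, with $\varphi_p(0)=p$. These charts orient $M$, see Section~\ref{ss:heis}.

\begin{thm}\label{t:approx}
Let $h:M\to N$ be an orientation-preserving homeomorphism between $L$-manifolds such that $h$ and $h^{-1}$ have a modulus of continuity $\omega$. For every $\eps>0$ there is an $L'$-bi-Lipschitz homeomorphism $f:M\to N$ with $\sup d(f,h)\le\eps$, where $L'$ depends only on $L$, $\omega$ and $\eps$.
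\end{thm}

The Euclidean prototype is due to D.~Sullivan \cite{Su} and to P.~Tukia and J.~V\"ais\"al\"a \cite{TV}. We follow their scheme, which patches local approximations by means of the immersion trick of Edwards and Kirby \cite{EK}. Gromov's $h$-principle on a Whitney decomposition replaces Sullivan's hyperbolic manifolds. Smooth contact maps are too rigid to provide the local approximations. We get them from Eliashberg's classification \cite{El}, after placing an overtwisted contact manifold in $\Hei$ by a nonsmooth bi-Lipschitz map.

The model for our examples is the automorphism $(x,y,t)\mapsto(kx,k^{-1/2}y,k^{1/2}t)$, which has distortion $k^3$. Dividing $\Hei$ by a lattice in the $(y,t)$-plane and by an involution gives a cylinder $S^2\times\R$, and the automorphism makes this cylinder $k$ times longer. The cross-sections of the image degenerate near rational values of $x$. We repair them at a summable cost, and use Theorem~\ref{t:approx} to identify both cylinders with $\Hei\setminus\{0\}$.

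We record two applications. Recall from \cite{AFW} that the average derivative $a_f(p)$ is the exponential of the mean of $\frac14\log J_f$ over $B(p,d(p,\partial\Omega))$. The Koebe theorem states that $a_f(p)$ agrees with $d(f(p),\partial\Omega')/d(p,\partial\Omega)$ up to a factor $c_K$.

\begin{cor}\label{c:koebe}
The Koebe constant satisfies $c_K\ge c\exp(cK^{1/3})$ for an absolute $c>0$.
\end{cor}

\begin{cor}\label{c:domains}
Two domains $\Omega,\Omega'\subsetneq\Hei$ are quasiconformally equivalent if and only if some orientation-preserving homeomorphism between them is, together with its inverse, uniformly continuous in the quasihyperbolic metrics.
\end{cor}

\noindent\textbf{Structure of the paper.}
Section~\ref{s:prelim} fixes notation and states the results that we quote. Section~\ref{s:ot} constructs the overtwisted model, and Section~\ref{s:approx} contains the proof of Theorem~\ref{t:approx}. Theorem~\ref{t:main} is proved in Section~\ref{s:main}, which uses Sections~\ref{s:ot} and~\ref{s:approx} only through Theorem~\ref{t:approx}. The corollaries are derived in Section~\ref{s:appl}.

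\section{Definitions and preliminaries}\label{s:prelim}

\subsection{The Heisenberg group and its mappings}\label{ss:heis}
We use the group law
\[
(x,y,t)*(x',y',t')=(x+x',y+y',t+t'+xy').
\]
The horizontal distribution is $\xi=\ker(dt-x\,dy)$, and $d$ is the sub-Riemannian distance for the orthonormal frame $\partial_x$, $\partial_y+x\partial_t$. Left translations and the dilations $\delta_\lambda(x,y,t)=(\lambda x,\lambda y,\lambda^2t)$ are affine maps. We put $\|(x,y,t)\|=(x^4+y^4+t^2)^{1/4}$.

A homeomorphism is $K$-quasiconformal if its metric dilatation $H_f$ is bounded and $H_f\le\sqrt K$ almost everywhere. This is equivalent to the analytic definition with $\|D_Hf\|^4\le KJ_f$. The inverse is then $K$-quasiconformal, and the change of variables formula holds; see \cite{KR} and \cite[Section 2.3]{AFW}.

An \emph{$L$-embedding} is an open topological embedding which is locally $L$-bi-Lipschitz. If the constant is allowed to depend on the point, we speak of a \emph{Lipschitz embedding}. For contact manifolds these terms refer to sub-Riemannian distances, and the second does not depend on their choice. Lipschitz embeddings between open subsets of $\Hei$ preserve orientation, since they are Pansu differentiable almost everywhere \cite{Pa} and graded automorphisms of $\Hei$ have positive determinant.

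\begin{lemma}\label{l:glue}
Let $f:M\to N$ be a homeomorphism of length spaces which is isometric on a closed set $E$ and an $L$-embedding on $M\setminus E$. Then $f$ is $L$-bi-Lipschitz.
\end{lemma}

\begin{proof}
Cut a path at its first and last points in $E$, and estimate the distance between the images of the endpoints of each of the three pieces. Argue in the same way for $f^{-1}$.
\end{proof}

\subsection{Tools from contact topology}
A contact vector field $Y$ is determined by its Hamiltonian $\alpha(Y)$, where $\alpha$ is a contact form, and every function is a Hamiltonian. Hence contact flows can be cut off, and isotopies of contact embeddings of compact sets extend to compactly supported contact isotopies. In a connected contact manifold, such isotopies act transitively on pairs of germs, at distinct points, of coorientation-preserving contact embeddings. See \cite[Chapter 2]{Gei} for these facts.

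A contact $3$-manifold is \emph{overtwisted} if it contains an embedded disc with Legendrian boundary along which the contact framing agrees with the framing given by the disc. In the next theorem, plane fields are cooriented and contact structures induce a fixed orientation. See \cite{El} and \cite[Theorems 1.1, 1.2 and Corollary 1.4]{BEM}.

\begin{thm}[Eliashberg]\label{t:el}\leavevmode
\begin{enumerate}
\item A plane field on a $3$-manifold which is contact near a closed set is homotopic, relative to that set, to a contact structure.
\item On a closed ball, each homotopy class of plane fields relative to a contact germ along the boundary contains an overtwisted contact structure. It is unique up to isotopy relative to the boundary.
\item An open $3$-ball with any contact structure has a contact embedding into any overtwisted $3$-manifold.
\end{enumerate}
\end{thm}

A \emph{formal contact immersion} between contact $3$-manifolds is a continuous map covered by a fibrewise isomorphism of the tangent bundles that respects the contact planes and their conformal symplectic structures. For the following, see \cite[Section 3.4.3]{Gr} and \cite[Chapters 15--16]{EM}.

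\begin{thm}[Gromov]\label{t:gr}
Let $P$ be a compact polyhedron of positive codimension in the source. Suppose that a formal contact immersion is genuine, that is, given by a contact immersion and its differential, near a closed polyhedron $P_0$. Then it can be deformed, relative to $P_0$ and inside any given neighbourhood of $P$, to one which is genuine near $P\cup P_0$.
\end{thm}

\begin{quote}\textbf{Convention.} Contactomorphisms are smooth. The positive constants $c$ and $C$ may change from line to line, and $a\simeq b$ means $cb\le a\le Cb$.\end{quote}

\section{An overtwisted model for $\Hei$}\label{s:ot}

This section is devoted to the following auxiliary result.

\begin{proposition}\label{p:ot}
Some overtwisted contact $3$-manifold admits a Lipschitz embedding into $\Hei$.
\end{proposition}

We consider a band whose complement has a contact symmetry $\rho$ that does not extend across the band. We wind the band up repeatedly, with uniformly bounded distortion, so that its cross-sections shrink to points. In the limit $\rho$ extends. Topologically this is a shrinking argument in the style of Bing \cite{Bi} and Andrews--Curtis \cite{AC}. The use of translation-invariant contact forms goes back to Lutz \cite{Lu} and Giroux \cite{Gi}.

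\subsection{The band and its symmetry}
Let $W=(-\pi,\pi)\times\R^2$, with coordinates $(\theta,y,t)$ and with contact form and orthonormal horizontal frame
\[
\alpha=\cos\theta\,dt+\sin\theta\,dy,\qquad X_1=\partial_\theta,\qquad X_2=\cos\theta\,\partial_y-\sin\theta\,\partial_t.
\]
The field with Hamiltonian $H$ is
\begin{equation}\label{e:ham}
H(\cos\theta\,\partial_t+\sin\theta\,\partial_y)-(X_2H)X_1+(X_1H)X_2.
\end{equation}
The \emph{band} is $B=\{|\theta|\le\pi/2,\ y=0\}$. \emph{Invariant} will mean compatible with all translations in $t$.

A point of $W$ is a covector direction on the $(y,t)$-plane. So for an increasing diffeomorphism $\sigma$ of $\R$ and for $\mu>0$, the planar maps $(y,\sigma(t))$ and $(\mu y,t)$ lift to contactomorphisms $P_\sigma$ and $C_\mu$ of $W$. They commute and preserve $B$. We write $P_\lambda$ when $\sigma(t)=\lambda t$.

\begin{lemma}
There is an invariant continuous function $R\ge0$ on $W$ which vanishes exactly on $B$, is smooth elsewhere, and satisfies $R\circ C_\mu=\mu R$. Each set $\{R\le r\}$, $r>0$, is a compact disc times the $t$-axis. Moreover, $W\setminus B$ has an invariant contactomorphism $\rho$ which preserves $R$, commutes with all $C_\mu$, and reverses the sign of $\alpha$.
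\end{lemma}

\begin{proof}
Let $u=-\cos\theta/|\sin\theta|$ for $|\theta|\ge\pi/2$, and $u=0$ otherwise. The map $C_\mu$ multiplies both $y$ and $u$ by $\mu$. Let $e^s$ be the length of $(y,u)$ in a smooth norm that equals $|y|$ for $|u|\le|y|/2$. Then $s$ is smooth off $B$, and $\{s=0\}$ is a circle times the $t$-axis.

We obtain coordinates $(\varphi,s,t)\in S^1\times\R^2$ on $W\setminus B$ in which the contact structure is $\ker(A_1dt+A_2ds+A_3d\varphi)$ with $A_i=A_i(\varphi)$. The vector $(A_1,A_2)$ is a positive multiple of $(\cos\theta,y\sin\theta)$, so it winds twice around $0$.

The equation $A_1b_1+A_2b_2=A_3$ has a smooth solution $(b_1,b_2)$ on the circle. Adding a suitable function times $(-A_2,A_1)$, we give it mean zero. Adding primitives of $b_1$ and $b_2$ to $t$ and $s$ then removes $A_3$. By the contact condition, the argument of $(A_1,A_2)$ has nonzero derivative. Hence we can reparametrize the circle so that the structure is $\ker(\cos2\varphi\,dt+\sin2\varphi\,ds)$. In these coordinates let $R=e^s$, and let $\rho$ add $\pi/2$ to $\varphi$.
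\end{proof}

The sets $T_r=\{R<r\}$ are called \emph{tubes}. Note that $R\circ P_\sigma\simeq R$ if $\sigma'\simeq1$.

\begin{definition}
A contactomorphism of $W$ is \emph{tame} if it has the form $\Phi P_\sigma$. Here $\log\sigma'$ is bounded with all its derivatives, and $\Phi$ is the time-one map of a time-dependent Hamiltonian which is supported in a tube and bounded with all its derivatives. A family is \emph{uniformly tame} if the tube and the bounds can be chosen uniformly.

A contact map is \emph{$C$-regular} if its horizontal differential $A$, written in given frames, satisfies
\[
\|A\|\le C,\qquad\|A\|\,\|A^{-1}\|\le C,\qquad\|X_iA\|\le C\|A\|.
\]
\end{definition}

Both properties are preserved, quantitatively, under composition.

\subsection{Winding up the band}
\begin{lemma}\label{l:wind}
After $R$ is multiplied by a suitable constant, there is $C_0$ with the following property. For every $\eps>0$ there is a tame map $u$ which is $C_0$-regular on $T_4$, satisfies $\|D_Hu\|\le\eps$ there, and maps $T_4$ into $T_\eps$.
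\end{lemma}

\begin{proof}
{\sc Step 1: long bands.} Consider the contact form $dz-p\,dx$ on $\R^3$. If $\chi$ and $m$ are functions of $x$ with $\chi'>0$ and $m>0$, then
\begin{equation}\label{e:jet}
(x,z,p)\mapsto\big(\chi,\ mz,\ (mp+m'z)/\chi'\big)
\end{equation}
is a contact map. It takes the $1$-jet of a function $w$ to that of $(mw)\circ\chi^{-1}$.

Fix a smooth even function $w$, nonincreasing on $[0,\infty)$, with $w=1$ on $[0,1]$ and $w=3-x$ for $x\ge5/2$. For real $n\ge0$ put $w_n(x)=w(\max\{|x|-n,0\})$. Let $J_n$ be $\R^3$ with the \emph{translations} $(x,z+sw_n,p+sw_n')$, $s\in\R$, and with the translation-invariant frame
\[
X_1=\partial_x+p\partial_z+(w_n''/w_n)z\partial_p,\qquad X_2=\partial_p.
\]
The invariant function $y_n=w_np-w_n'z$ satisfies $X_1y_n=0$ and $X_2y_n=w_n$.

The coordinates $(\theta,\ t\cos\theta+y\sin\theta,\ y\cos\theta-t\sin\theta)$ present $W$ in the same way, with $\cos$ in place of $w_n$. We identify $J_0$ with $W$ by \eqref{e:jet}, using an odd diffeomorphism $\chi:\R\to(-\pi,\pi)$ with $\chi'(0)=1$ and $\chi(3)=\pi/2$, and $m=\cos\chi/w$. This identification respects translations, so it is regular on each tube in both directions. We have $B=\{|x|\le3,\ y_0=0\}$. Along $\Sigma_0=\{x=0\}=\{\theta=0\}$ we have $z=t$, $p=y$ and $\alpha=dz-p\,dx$.

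Let $I=\int_0^3w^{-1/2}$ and $\lambda_n=I^2/(I+n)^2$. Define a new odd diffeomorphism $\chi$ of $\R$ by
\[
\chi'^2w_n=\lambda_n\,w(\chi),\qquad \chi(x)=3+\lambda_n(x-n-3)\quad\text{for }x\ge n+5/2.
\]
The choice of $\lambda_n$ makes these conditions compatible with $\chi(0)=0$. Formula \eqref{e:jet} with $m=\chi'^2$ gives a contactomorphism $\iota_n:J_n\to J_0$. It depends smoothly on $n$ and turns translation by $s$ into translation by $\lambda_ns$. We have $\chi'^2\le2\lambda_n$ and, with $\nu=\chi''/\chi'$,
\[
y_0\circ\iota_n=\frac{\chi'^3}{\lambda_n}\,y_n,\qquad
D_H\iota_n=\chi'\begin{pmatrix}1&0\\3\nu y_n/w_n&1\end{pmatrix}.
\]
The function $\nu$ vanishes for $|x|\ge n+5/2$. Elsewhere $w_n\ge1/2$ and $w(\chi)\ge\lambda_n/2$, so that $b=\chi'/w(\chi)\le2$. The identities
\[
2\nu=bw'(\chi)-w_n'/w_n,\qquad b'=b\nu-b^2w'(\chi)
\]
bound $\nu$ and $\nu'$ independently of $n$. Thus, for fixed $D$, the maps $\iota_n$ are uniformly regular on $\{|x|\le n+D,\ |y_n|\le D\}$. As $n\to\infty$, their horizontal differentials and $R\circ\iota_n$ tend to zero uniformly on these sets.

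\smallskip
{\sc Step 2: making the band cross $\Sigma_0$.} We construct a contactomorphism $\Psi$, generated by a Hamiltonian which is $2\pi$-periodic in $t$ and supported in a tube, with the following property.

\begin{quote}
$(*)$ In some tube, $\Psi^{-1}(\Sigma_0)$ is a union of graphs $t=\tau_i(\theta,y)$, $i\in\Z$, with $\tau_i<\tau_{i+1}$ and $\tau_{i+2}=\tau_i+2\pi$. Near the $i$-th graph, $\Psi_*\partial_t=(-1)^i\partial_x$.
\end{quote}

Choose a smooth compactly supported $\beta$ with $\beta(\eta)=2\eta^2$ for $|\eta|\le2$. For $0\le s\le1$, the functions $\eta=y+\cos t$ and $\zeta_s=t+s\beta(\eta)$ are coordinates on the $(y,t)$-plane. The form $d\zeta_s=(1-s\beta'\sin t)dt+s\beta'dy$ is never a nonpositive multiple of $dt$. Hence
\[
d\zeta_s=r_s(\cos\theta_s\,dt+\sin\theta_s\,dy),\qquad r_s>0,\quad|\theta_s|<\pi.
\]
Let $\Sigma_s\subset W$ be the graph of $\theta_s$, with coordinates $(\zeta,\eta)=(\zeta_s,\eta)$.

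For a contact field $Y$ near $\Sigma_s$ put $k=-r_s\alpha(Y)|_{\Sigma_s}$. The map $(q,x)\mapsto\exp(xY)(q)$, $q\in\Sigma_s$, pulls $\alpha$ back to a positive multiple of $d\zeta-k\,dx$. So $Y$ is transverse to $\Sigma_s$ exactly where $\partial_\eta k\ne0$. There $(x,\zeta,k)$ are contact coordinates in which $Y=\partial_x$.

For $s=1$ and $Y=-\partial_t$, the function $k$ is $k_*=1-\beta'\sin t$. Along $y=0$,
\[
\zeta=t+2\cos^2t,\qquad k_*=1-2\sin2t,\qquad\partial_\eta k_*=4(4\cos^3t-\sin t).
\]
Thus $\Sigma_1\cap B=\{y=0,\ k_*\ge0\}$ consists of arcs $a_i$ lying over the $t$-intervals $[-7\pi/12,\pi/12]+i\pi$. On $a_i$ we have $(-1)^i\partial_\eta k_*>0$. In particular $\partial_t$ is transverse to $\Sigma_1$ along $a_i$, and $\theta$ maps $a_i$ diffeomorphically onto $[-\pi/2,\pi/2]$. Hence $\Sigma_1$ meets a thin tube in a sequence of graphs.

We next find a function $k$ on $\Sigma_1$, $2\pi$-periodic in $\zeta$, such that
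\begin{equation}\label{e:k}
\partial_\eta k>0,\qquad k=(-1)^ik_*\text{ near }a_i,\qquad k=\eta-\cos\zeta\text{ for large }|\eta|.
\end{equation}
The function $\zeta$ is injective on each $a_i$. The images are translates by $i\pi$ of an interval of length $2\pi/3+\sqrt3\in(\pi,2\pi)$. So a line $\zeta=\mathrm{const}$ meets at most two arcs. If it meets two, they are consecutive, and the two points are not both endpoints.

Let $t<t'$ be the parameters of two such points, on $a_i$ and $a_{i+1}$. Then $2\cos^2t-2\cos^2t'=t'-t\ge\pi/3$. Since $(-1)^i\cos t>-1/2$, this forces $(-1)^i\cos t>|\cos t'|$. So the point on the even arc has the larger $\eta$, and it also has the larger prescribed value of $k$. Thus \eqref{e:k} can be solved near each line, and a partition of unity in $\zeta$ gives $k$.

Put $k_s=(1-s)(\eta-\cos\zeta)+sk$ on $\Sigma_s$. By extending Hamiltonians, choose a smooth family of periodic contact fields $Y_s$ inducing $k_s$. We can arrange that $Y_s=\partial_x$ if $s=0$ or $|y|$ is large, and that $Y_1=(-1)^{i+1}\partial_t$ near $a_i$. The inverses of the charts $(x,\zeta_s,k_s)$ form an isotopy of contact embeddings of a neighbourhood of $\Sigma_0$. It starts at the inclusion and is stationary for large $|y|$. Extend it in $W/2\pi\Z$, and let $\Psi$ be the inverse of the lifted time-one map. After a shift of the index, this gives $(*)$. We normalize $R$ so that $(*)$ holds on $\overline T_5$.

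\smallskip
{\sc Step 3: stretching.} Let $S_v(x,z,p)=(x+v,z,p)$ and $q=(\theta,y)$. Define $E_n:T_5\to J_n$ by
\begin{align*}
E_n(q,\,t+(2i+1)n)&=S_{(-1)^in}\Psi(q,t),&&\tau_i(q)\le t\le\tau_{i+1}(q),\\
E_n(q,\,\tau_i(q)+2in+v)&=S_{(-1)^iv}\Psi(q,\tau_i(q)),&&|v|\le n.
\end{align*}
This cuts $\Psi(T_5)$ along $\Sigma_0$, moves the two sides apart, and inserts straight pieces. By $(*)$, $E_n$ is a contact embedding which depends smoothly on $n$. It turns translation by $2\pi+4n$ into translation by $2\pi$.

In the given frames, $D_HE_n$ is locally a translate of $D_H\Psi$. So the maps $E_n$ are uniformly regular, and their images lie in $\{|x|\le n+D,\ |y_n|\le D\}$ for a fixed $D$. By Step 1, $u_n=\iota_nE_n$ satisfies the required estimates when $n$ is large.

\smallskip
{\sc Step 4: tameness.} Let $\ell_s=1+2s/\pi$ and $v_s=P_{1/\lambda_s}u_sP_{\ell_s}$ for $0\le s\le n$. These embeddings commute with translation by $2\pi$, and $v_0=\Psi$. Choose $\mu$ so small that all $v_sC_\mu$ are defined on $P_{\ell_n}^{-1}(\overline T_4)$. On this set $v_n$ is isotopic to $v_nC_\mu$, then to $\Psi C_\mu$, and then to the inclusion, always through periodic contact embeddings. Isotopy extension in $W/2\pi\Z$ shows that $v_n$ agrees there with a tame map. Hence so does $u_n$ on $T_4$.
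\end{proof}

\subsection{Adapting to a metric}
To iterate Lemma~\ref{l:wind} we must undo the distortion that it creates. A \emph{metric} is a smooth field $G$ of positive definite matrices in the frame $X_1,X_2$. Its \emph{eccentricity} is $\|G\|\|G^{-1}\|$. A metric on $T_4$ is \emph{$\Lambda$-controlled} if its eccentricity is at most $\Lambda$ and $\|X_iG\|\le\Lambda\|G\|$.

\begin{lemma}\label{l:norm}
For each $\Lambda$ there are $r>0$ and a uniformly tame family with the following property. For every $\Lambda$-controlled $G$, the family contains a map $\psi$ such that $\psi(T_r)\subset T_1$ and $\psi^*G$ has eccentricity at most $30$ on $T_r$.
\end{lemma}

\begin{proof}
All bounds below depend only on $\Lambda$. By Chow's theorem, $G/\sqrt{\det G}$ is uniformly continuous on $T_3$. Mollifying, we replace it on $T_2$ by a metric within a factor $2$ of it whose derivatives are all bounded. It suffices to achieve $\psi(B)\subset T_{1/2}$ and eccentricity at most $7$ on $B$ for this metric. We construct $\psi$ as a composition of three maps. After each step $G$ denotes the pulled-back metric, normalized to determinant one.

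First, by \eqref{e:ham}, the time-one map of $\frac12b(t)\cos^2\theta$ fixes the edges $\{\theta=\pm\pi/2,\ y=0\}$. There it fixes $X_2$ and sends $X_1$ to $X_1+bX_2$. Near each edge take $b=-G_{12}/G_{22}$, and cut off inside $T_{1/2}$. This makes $G_{12}=0$ on the edges.

Second, put $\ell(s)=\int_{-\pi/2}^{\pi/2}(G_{11}(v,0,s)/\cos v)^{1/2}dv$ and $\ell_*=\int_{-\pi/2}^{\pi/2}(\cos v)^{-1/2}dv$. Define $\sigma(t)$ and $\vartheta(\theta,t)$ by $\sigma(0)=0$, $\sqrt{\sigma'}=\ell(\sigma)/\ell_*$, and
\[
\int_{-\pi/2}^{\vartheta}\Big(\frac{G_{11}(v,0,\sigma(t))}{\cos v}\Big)^{1/2}dv=\int_{-\pi/2}^{\theta}\Big(\frac{\sigma'(t)}{\cos v}\Big)^{1/2}dv.
\]
The squares of these integrals are smooth functions of the upper limit, with positive derivative at $-\pi/2$. The same holds for the complementary integrals at $\pi/2$. Hence $(\vartheta,\sigma)$ is a diffeomorphism of $B$ which, with its inverse, has bounded derivatives.

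This diffeomorphism is $P_\sigma|_B$ followed by a map that preserves each segment $t=\mathrm{const}$. The linear isotopy to the latter map is generated by a field $aX_1$ that vanishes on the edges. It extends to a contact isotopy by means of the Hamiltonian $-ay/\cos\theta$, extended smoothly past the edges and cut off.

Along $B$, the resulting tame map sends $X_1$ to $\vartheta_\theta X_1$ and has horizontal determinant $\sigma'\cos\vartheta/\cos\theta$. It therefore makes $G_{11}=1$ on $B$. Its horizontal differential is diagonal on the edges, so $G_{12}=0$ there still holds.

We now have $G=\left(\begin{smallmatrix}1&\kappa\\\kappa&1+\kappa^2\end{smallmatrix}\right)$ on $B$, with $|\kappa|\le1$ on a uniform neighbourhood of the edges. The time-one map of $\frac12b(\theta,t)y^2$ fixes $B$ and replaces $\kappa$ by $\kappa-b\cos^2\theta$. Taking $b=\kappa/\cos^2\theta$, cut off inside that neighbourhood, gives $|\kappa|\le1$ on all of $B$. The eccentricity is then less than $7$.
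\end{proof}

\begin{proposition}\label{p:refine}
There are a constant $\Lambda$ and a uniformly tame family $\mathcal E$ such that for every $\Lambda$-controlled $G$ some $e\in\mathcal E$ has the following properties: $e(T_4)\subset T_1$, $\|D_He\|\le1/2$ on $T_4$, and $e^*G$ is $\Lambda$-controlled.
\end{proposition}

\begin{proof}
Let $\Lambda=30(C_0+1)^2$ and $e=\psi u$, with $\psi$ from Lemma~\ref{l:norm} and $u$ from Lemma~\ref{l:wind} for some $\eps\le r$. Put $G'=\psi^*G$ and $A=D_Hu$. Then $\|X_iG'\|\le C(\Lambda)\|G'\|$ on $T_r$. The metric $G''=e^*G=A^T(G'\circ u)A$ has eccentricity at most $30C_0^2$, and
\[
\|X_iG''\|\le\big(2C_0+2\eps C(\Lambda)\big)\|A\|^2\|G'\circ u\|\le30\big(2C_0+2\eps C(\Lambda)\big)\|G''\|.
\]
It remains to fix $\eps$ sufficiently small in terms of $\Lambda$.
\end{proof}

\subsection{Passing to the limit}
\begin{lemma}\label{l:shell}
Let $e\in\mathcal E$ satisfy $e(T_4)\subset T_1$. There is a contactomorphism $\rho_e$ of $W\setminus e(B)$ which equals $\rho$ outside $T_2$ and equals $e\rho e^{-1}$ on $e(T_4\setminus B)$. On $\overline T_3\setminus e(T_3)$, the derivatives and the $t$-displacements of $\rho_e^{\pm1}$ are bounded independently of $e$.
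\end{lemma}

\begin{proof}
Write $e=\Phi P_\sigma$. Put $\kappa_s=(1-s)\mathrm{id}+s\sigma^{-1}$ and $\rho_s=P_{\kappa_s}^{-1}\rho P_{\kappa_s}$. Since $\rho$ is invariant, $\rho_s$ does not change if $\kappa_s$ is replaced by $\kappa_s-\kappa_s(t_0)$, whose $s$-derivative is bounded near $t_0$. So the generator $Y_s$ of the isotopy $\rho_s\rho^{-1}$ is uniformly bounded, with its derivatives, on each set $\{a\le R\le b\}$ with $a>0$. It commutes with all $C_\mu$, and hence $|Y_s\log R|\le C$ on $W\setminus B$.

Cut off the Hamiltonian of $Y_s$ between $T_r$ and $T_{2r}$. If $r$ is a sufficiently large constant, we obtain a contactomorphism $\hat\rho$ of $W\setminus B$ which equals $\rho$ outside $T_{2r}$ and equals $\rho_1=P_\sigma\rho P_\sigma^{-1}$ on $P_\sigma(T_4\setminus B)$. We may assume that $\Phi$ is supported in $T_{2r}$.

Cutting off the flow $C_\mu$ between $T_1$ and $T_2$ gives an invariant contactomorphism $Q$ which is the identity on $T_1$ and equals $C_{1/r}$ outside $T_{2r}$. Take $\rho_e=Q\Phi\hat\rho\,\Phi^{-1}Q^{-1}$.
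\end{proof}

\begin{proposition}\label{p:extend}
There is a bi-Lipschitz homeomorphism $f$ of $W$ which equals $\rho$ outside $T_3$.
\end{proposition}

\begin{proof}
Start with the standard metric $G_0$ and apply Proposition~\ref{p:refine} repeatedly. We get maps $e_k\in\mathcal E$ such that, with $F_k=e_1\cdots e_k$, all metrics $G_k=F_k^*G_0$ are $\Lambda$-controlled. Let $N_k=F_k(\overline T_3)$ and $\Gamma=\bigcap N_k$. Define
\[
f=\rho\ \text{ off }N_0,\qquad f=F_k\,\rho_{e_{k+1}}F_k^{-1}\ \text{ on }N_k\setminus N_{k+1},\qquad f=\mathrm{id}\ \text{ on }\Gamma.
\]
Adjacent formulas agree near $\partial N_k$. So $f$ is a contactomorphism of $W\setminus\Gamma$ which preserves each set $N_k\setminus N_{k+1}$.

Let $p=F_k(q)$ lie in this set. By Lemma~\ref{l:shell} and Chow's theorem, $q$ and $\rho_{e_{k+1}}(q)$ are joined in $T_4$ by a horizontal curve of length at most $C$. Hence $d(p,f(p))\le C2^{-k}$. Since $\Gamma$ lies in the interior of each $N_k$, it follows that $f$ is a homeomorphism.

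Along the same curve $\|G_k\|$ changes by a bounded factor, and the eccentricity of $G_k$ is bounded. So $\|D_Hf^{\pm1}\|\le C$ off $\Gamma$. Now apply Lemma~\ref{l:glue}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:ot}]
In cylindrical coordinates $(r,\psi,t)$ on $\R^3$, consider $\alpha_0=h\,dt+\beta$ with $h=r^2-1$ and $\beta=-r^2d\psi$. Since $-\alpha_0=dt+r^2d(\psi-t)$, this contact manifold is contactomorphic to $\Hei$. Let $a$ be an embedded planar arc which has its endpoints on the unit circle, is radial near them, and otherwise lies in $\{r>1\}$.

Choose coordinates $(s,y)$ near $a$ such that $y=0$ on $a$ and the $s$-lines are radial near the unit circle. Then $\beta(\partial_s)/h$ is smooth. Adding its primitive in $s$ to $t$ turns $\alpha_0$ into $h\,dt+h_1dy$. By the contact condition, $\theta=\arg(h+ih_1)$ can replace the coordinate $s$, and it runs through $[-\pi/2,\pi/2]$ along $a$. So a neighbourhood of $a\times\R$ is invariantly identified with a closed tube $D\times\R\subset W$, with $\alpha_0$ a positive multiple of $\alpha$.

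Conjugating the map of Proposition~\ref{p:extend} by some $C_\mu$, we get a Lipschitz embedding $f$ of $D\times\R$ onto itself which equals $\rho$ near the boundary. Let $\tilde\rho$ be an invariant diffeomorphism of $D\times\R$ which also equals $\rho$ near the boundary. Replace $\ker\alpha$ by $\ker\tilde\rho^*\alpha$ in the tube. This gives a contact structure $\xi'=\ker(h'dt+\beta')$ on $\R^3$, with an invariant form equal to $\alpha_0$ outside the tube. The map $f^{-1}\tilde\rho$, extended by the identity, is a Lipschitz embedding of $(\R^3,\xi')$ onto $(\R^3,\ker\alpha_0)$.

It remains to show that $\xi'$ is overtwisted. Since $\rho$ reverses the sign of $\alpha$, the set $D\cap\{h'<0\}$ is the preimage under $\tilde\rho$ of the strip $D\cap\{h>0\}$. It joins the two arcs of $\partial D$ on which $h<0$. So $\{h'<0\}$ is a disc with a strip attached, that is, an annulus.

By the contact condition, $\beta'$ is nonzero along both boundary circles and has the same sign on them relative to the boundary orientation. Hence the integral of $\beta'/h'$ over a core circle tends to $+\infty$ at one end of the annulus and to $-\infty$ at the other. It therefore vanishes on some embedded core circle. That circle lifts to a closed Legendrian curve, which bounds a graph over a planar disc. Along the curve, $\partial_t$ is transverse both to the graph and to $\xi'$, so the two framings agree.
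\end{proof}

\section{An approximation theorem}\label{s:approx}

\subsection{A Schoenflies lemma}
The next lemma adapts the Mazur--Morse argument, which was used for quasiconformal and Lipschitz maps of $\R^n$ in \cite{Ge1,GV}.

\begin{lemma}\label{l:sch}
Let $f$ be an $L$-embedding of $\{1/2<\|p\|<2\}$ into $\Hei$ which takes the inner side of the sphere $\|p\|=1$ to the bounded side of its image. Then there is an $L'$-embedding of $\{\|p\|<2\}$ which equals $f$ for $\|p\|\ge1$, where $L'$ depends only on $L$.
\end{lemma}

\begin{proof}
All auxiliary maps below depend only on $L$. Fix a point $p_0$ in $A=\{3/4<\|p\|<1\}$, and assume that $f(p_0)=p_0$. The set $f(A)$ lies between two balls about $p_0$ of controlled radii. Let $\mu$ be a contactomorphism of $\Hei$ which is the identity near $p_0$ and maps the larger ball into the smaller one. Then $g=f^{-1}\mu f$ is the identity on a controlled neighbourhood of $p_0$. It suffices to find an extension $G$ of $g$ from a neighbourhood of the unit sphere, because $\mu^{-1}fG$ then extends $f$.

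In the contact sphere $\Hei\cup\{\infty\}$, the complement of $A$ consists of an inner ball $D_1$ and an outer ball $D_2$. Let $E_1,E_2$ be the corresponding components of the complement of $g(A)$. We need a homeomorphism $G$, locally bi-Lipschitz with controlled constant, from the complement of $D_2$ to that of $E_2$, with $G=g$ near $D_2$.

Move $p_0$ to $\infty$ by a rotation of the sphere. Then the sets $D_i$, $E_i$ and the support of $g$ lie in a ball $O\subset\Hei$. Choose a contracting dilation $\tau$, centred outside $\overline O$, such that $\overline O$ lies inside one fundamental ring of $\tau$. Let $a_i\in D_i$ be the original points $0$ and $\infty$. Choose a thin neighbourhood $N$ of an arc from $a_1$ to $\tau a_2$ such that the sets $\tau^kN$, $k\in\Z$, are disjoint. There is a contact embedding $\phi:\overline O\to N$ with $\phi=\mathrm{id}$ near $a_1$ and $\phi=\tau$ near $a_2$.

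A cut-off of the original dilation flow shrinks $D_i$ towards $a_i$ inside $O$. Precomposing $g$ with the inverse of such a map, we may assume that $\phi=\mathrm{id}$ near $D_1$ and $\phi=\tau$ near $D_2$. For $k\ge0$ put
\[
G_0=\tau^kg\tau^{-k}\ \text{ on }\tau^kO,\qquad G_1=\tau^k\phi g\phi^{-1}\tau^{-k}\ \text{ on }\tau^k\phi(O),
\]
where these formulas make sense, and let both maps be the identity outside these sets. The domain of $G_0$ omits all $\tau^kD_1$ and $\tau^kD_2$. The domain of $G_1$ omits the same sets except $D_2$.

The map $G=G_0G_1^{-1}$ equals $\tau^k\phi^{-1}\tau^{-k}$ near $\tau^k\phi(E_1)$, and it equals $\tau^{k+1}\phi^{-1}\tau^{-k}$ near $\tau^k\phi(E_2)$. Extend it over these sets by the same formulas. Near $D_2$ it equals $g$. Its local bi-Lipschitz constants do not depend on $k$, and the argument of Lemma~\ref{l:glue} takes care of the centre of $\tau$.
\end{proof}

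\subsection{Local approximation}
\begin{lemma}\label{l:dense}
Let $D\subset\Hei$ be a smoothly embedded closed ball, and let $h$ be an orientation-preserving topological embedding of a neighbourhood of $D$ into $\Hei$. Then $h|_D$ is a uniform limit of restrictions of bi-Lipschitz homeomorphisms of $\Hei$.
\end{lemma}

\begin{proof}
Call two contact structures on a closed ball \emph{equivalent} if there is a bi-Lipschitz homeomorphism between them which is the identity near the boundary. We first show that structures which are homotopic as plane fields, relative to a neighbourhood of the boundary, are equivalent.

Let $\xi_*$ be an overtwisted structure on $\{\|p\|<2\}$ obtained from $\xi$ by a homotopy supported in $\{\|p\|<1/2\}$. By Theorem~\ref{t:el}(3) and Proposition~\ref{p:ot}, it has a Lipschitz embedding $g$ into $\Hei$. Lemma~\ref{l:sch}, applied after a small dilation, gives a Lipschitz embedding $g'$ of the standard ball which agrees with $g$ for $\|p\|\ge3/2$. So $g^{-1}g'$ is an equivalence between $\xi$ and $\xi_*$. Using a Darboux chart, we see that every contact structure on a ball is equivalent to a homotopic overtwisted one. The claim now follows from Theorem~\ref{t:el}(2).

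By the approximation theorems of Moise and Munkres \cite{Mo,Mu}, we may assume that $h$ is a smooth embedding. By the disc theorem, $h|_D$ is then the restriction of the time-one map, again denoted $h$, of an isotopy supported in the interior of a large closed ball. So $\xi_1=h^*\xi$ is homotopic to $\xi$ with compact support. Build the large ball from a collar of its boundary by attaching handles of diameter less than $\eps$. Let $N_k$ be the union of the collar and the handles of index at most $k$.

We construct contact structures $\zeta_{-1}=\xi,\zeta_0,\dots,\zeta_3=\xi_1$ such that $\zeta_k$ is homotopic to $\xi_1$ relative to a neighbourhood of $N_k$. Let $\eta_s$ be such a homotopy for $\zeta_{k-1}$. Enlarge the $k$-handles slightly to disjoint balls. Let $\chi$ be a cutoff function supported inside these balls and equal to $1$ near the handles. Apply Theorem~\ref{t:el}(1) to the plane field $p\mapsto\eta_{\chi(p)}(p)$, relative to $N_k$ and to the complement of the balls. This gives $\zeta_k$.

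By the claim, $\zeta_{k-1}$ and $\zeta_k$ are equivalent in each ball. Composing the four resulting maps, we get a bi-Lipschitz map $f:(\R^3,\xi)\to(\R^3,\xi_1)$ within $4\eps$ of the identity. The map $hf$ approximates $h$.
\end{proof}

\subsection{Cutting off a small embedding}
\begin{proposition}\label{p:cut}
For every $r>0$ there is $\eta>0$ with the following property. Let $E\subset B(0,1)$ be compact, and let $f$ be an $L$-embedding of the $r$-neighbourhood $U$ of $E$ into $\Hei$ which moves points by less than $\eta$. Then some $L'$-bi-Lipschitz homeomorphism of $\Hei$ equals $f$ on $E$, is the identity outside $U$, and moves points by less than $r$. Here $L'$ depends only on $L$ and $r$.
\end{proposition}

\begin{proof}
Enlarging $E$ and shrinking $U$ by means of a fixed finite cover by small balls, we reduce to finitely many pairs $E\subset U$. So constants may depend on the pair. Choose open sets $E\subset V\Subset U'\Subset U$.

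Let $Q=[-1,1]^3$ and $Q^*=[-2,2]^3$. For a large constant $M$, let $\mathcal S$ consist of the maps $S(q)=\delta_{2^{-k}}(\gamma*q)$, with $k\in\Z$ and $\gamma\in\Z^3$, such that
\[
M\le2^kd(S(0),\Hei\setminus V)\le5M.
\]
The interiors of the boxes $S(Q)$ cover $V$. The sets $S(Q^*)$ lie in $V$ and have small diameters, less than $r$. If $S(Q^*)$ meets $S'(Q^*)$, then $S^{-1}S'$ belongs to a fixed finite set. Colour $\mathcal S$ with finitely many colours so that such distinct $S,S'$ have different colours. An object on $V$ has \emph{finite type} if its pullbacks to $Q^*$ by the maps $S\in\mathcal S$ form a finite set.

Intersect each box with the planes spanned by the faces of all boxes that meet it. Let $P$ be the union of these intersections. It is a two-dimensional polyhedron of finite type, and the components of $V\setminus P$ are open convex polytopes. Let $E'$ be the union of the finitely many boxes that meet $E$.

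We construct a contact immersion $\iota$ of finite type, from a neighbourhood of $P\cup E'$ into $U'$, which is the inclusion near $E'$. Take a partition of unity $(\chi_S)$ of finite type subordinate to the boxes. Choose points $c_S$ close to $S(0)$ from a fixed finite set. Put
\[
u=\sum\chi_Sc_S,\qquad\lambda=\sum\chi_S2^{k(S)},
\]
but replace $c_S$ by the identity map and $2^{k(S)}$ by $1$ for the boxes that meet $E'$. Then $u(V)\subset U'$. The map $u$, covered by the differential of $\delta_\lambda$ in left-invariant frames, is a formal contact immersion of finite type. It is genuine near $E'$.

Now apply Theorem~\ref{t:gr} to the sets $P\cap S(Q)$, one colour at a time, working inside $S(Q^*)$ and relative to the part already treated. For each colour only finitely many different problems occur after pulling back by $S$. We use the same solution for the same problem. This preserves finite type and produces $\iota$.

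If $\eta$ is small, the equation $\iota\tilde f=f\iota$ defines, through local inverses of $\iota$, a map $\tilde f$ on a fixed neighbourhood of $P\cup E'$ of finite type. The conjugates $S^{-1}\tilde fS$ are $CL$-embeddings, and they are uniformly close to the identity when $\eta$ is small. On $E'$ we have $\tilde f=f$.

Let $\Pi$ be a component of $V\setminus(P\cup E')$. By Lemma~\ref{l:dense} there is a bi-Lipschitz embedding $j$ of $\{\|p\|\le2\}$ into $\Pi$ such that $\tilde f$ is defined on $\Pi\setminus j(\{\|p\|<1/2\})$. Up to the maps $S$, finitely many $j$ suffice. Lemma~\ref{l:sch}, applied to $\tilde fj$, fills in $\Pi$ without changing $\tilde f$ near $\partial\Pi$.

We obtain a locally $L'$-bi-Lipschitz local homeomorphism of $V$ which maps each $S(Q)$ into $S(Q^*)$. It is proper, hence a covering map, and it is homotopic to the identity along straight segments. So it is a homeomorphism of $V$. It extends continuously by the identity, and Lemma~\ref{l:glue} completes the proof.
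\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:approx}]
Fix $s>0$ small in terms of $L$ and $\omega$. On a fixed small ball, the maps $\varphi_{h(p)}^{-1}h\varphi_p$ lie in a compact family of orientation-preserving embeddings. We apply Lemma~\ref{l:dense} to a finite net in this family. It follows that for all $\eta>0$ and $p\in M$ there is an embedding $g_p:B(p,10s)\to N$ within $\eta$ of $h$ whose local bi-Lipschitz constant depends only on $L,\omega,\eta$.

We use the following consequence of degree theory. If an embedding of $B(p,r)$, $r\le s$, is sufficiently close to $h$ in terms of $r,L,\omega$, then its image contains $h(B(p,r/2))$.

Colour a maximal $s$-separated subset of $M$ with $m=m(L)$ colours so that distinct points of the same colour are more than $20s$ apart. Let $A_c$ be the union of the closed $s$-balls about the points of colour at most $c$. Let $A_c^r$ denote its open $r$-neighbourhood. We claim that for $r=4^{-c}s$ and every $\eta>0$ there is an $L_c$-embedding $f_c:A_c^r\to N$ within $\eta$ of $h$, where $L_c$ depends only on $L,\omega,\eta$.

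The claim is empty for $c=0$. Assume it for $c$, and take $f_c$ and the maps $g_p$ very close to $h$. For $p$ of colour $c+1$, let
\[
E_p=\{q\in\overline B(p,2s):d(q,A_c)\le r/2\}.
\]
The map $f_c^{-1}g_p$ is defined on the $r/4$-neighbourhood of $E_p$ and is close to the inclusion. These neighbourhoods are disjoint. So Proposition~\ref{p:cut}, applied in charts, gives a homeomorphism $u$ of $M$ which is close to the identity, has controlled constant, and equals $f_c^{-1}g_p$ on each $E_p$.

The maps $f_cu$ on $A_c^{r/2}$ and $g_p$ on $B(p,2s)$ agree on the overlaps. Together they define a map on $A_{c+1}^{r/2}$ which is close to $h$. Two points of $A_{c+1}^{r/4}$ with the same image are less than $r/4$ apart. They therefore lie in the domain of one of these embeddings and coincide. This proves the claim for $c+1$.

Finally $A_m=M$, and $f_m$ is onto by the degree argument. Since $M$ and $N$ are length spaces, $f_m$ is $L_m$-bi-Lipschitz.
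\end{proof}

\section{The optimal exponents}\label{s:main}

Throughout this section, $c$ and $C$ are absolute constants.

\subsection{Higher integrability}
The positive part of Theorem~\ref{t:main} is Gehring's argument \cite{Ge2}, with attention to the constants.

\begin{proposition}\label{p:geh}
If $f:\Omega\to\Omega'$ is $K$-quasiconformal, then $J_f\in L^{1+\eps}_{loc}$ for $\eps=cK^{-1/3}$.
\end{proposition}

\begin{proof}
Let $B$ be a ball of radius $r$ with $2B\Subset\Omega$. Let $\chi$ be a $1/r$-Lipschitz function equal to $1$ on $B$ and to $0$ off $2B$. Apply the Sobolev inequality $\|u\|_{4/3}\le C\|\nabla_Hu\|_1$ to $u=\chi\circ f^{-1}$, and change variables. This gives $|f(B)|^{3/4}\le CK^{1/4}r^{-1}\int_{2B}J_f^{3/4}$, that is,
\[
\frac1{|B|}\int_BJ_f\le CA\Big(\frac1{|2B|}\int_{2B}J_f^{3/4}\Big)^{4/3},\qquad A=K^{1/3}.
\]
Fix a ball $B_0\Subset\Omega$. Put $\varrho=d(\cdot,\Hei\setminus B_0)$ and $v=\varrho^4J_f$. Consider balls $B(p,r)$ with $4r\le\varrho(p)$ and with $4r>\varrho(p)$ separately. For the maximal function we obtain
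\[
Mv\le CA\,M(v^{3/4})^{4/3}+C|f(B_0)|.
\]
The weak type inequality and its converse then give, for $\lambda\ge C|f(B_0)|$,
\[
\int_{\{v>\lambda\}}v\le C\lambda\,|\{Mv>c\lambda\}|\le CA^{3/4}\lambda^{1/4}\int_{\{CAv>\lambda\}}v^{3/4}.
\]
Multiply by $\eps\lambda^{\eps-1}$ and integrate up to $T$. This yields
\[
\int v\min\{v,T\}^\eps\le C_f+C\eps A^{1+\eps}\int v\min\{v,T\}^\eps,
\]
where $C_f<\infty$ does not depend on $T$. For $\eps=c/A$ the last term can be absorbed. Now let $T\to\infty$.
\end{proof}

\subsection{A quotient of $\Hei$}
We write $/\pm$ for the quotient by the involution $(y,t)\mapsto(-y,-t)$. On $\Hei$ this involution is an isometry whose fixed set is the $x$-axis $\ell$.

\begin{lemma}\label{l:orb}
The space $\Hei/\pm$ is bi-Lipschitz equivalent to $\Hei$.
\end{lemma}

\begin{proof}
Write points off $\ell$ as $(x,0,0)*\delta_r(0,\cos\psi,\sin\psi)$. Doubling $\psi$ defines an orientation-preserving homeomorphism $h:(\Hei\setminus\ell)/\pm\to\Hei\setminus\ell$. Divide both length elements by $r$. Dilations and translations along $\ell$ then act isometrically and cocompactly, and they commute with $h$. So Theorem~\ref{t:approx} applies.

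The resulting map changes $r$ by a bounded factor and $x$ by at most $Cr$. It is therefore a $C$-embedding for the original metrics, and it extends continuously by the identity on $\ell$. Apply Lemma~\ref{l:glue}.
\end{proof}

\subsection{A path of flat tori}
For $z=x+i\eps$ in the upper half-plane, let
\[
\sigma_z=\eps\,dy^2+\eps^{-1}(dt-x\,dy)^2.
\]
This is a flat metric of area one on $T^2=\R^2/\Z^2$. If $\varrho$ denotes the hyperbolic distance, then $\sigma_z\le e^{\varrho(z,z')}\sigma_{z'}$. Let $\mathcal O$ be the $\mathrm{SL}_2(\Z)$-orbit of $i$. Its points correspond to square tori.

The horocycle $\operatorname{Im}z=1/k$ has length $k$ per period, but it makes excursions far from $\mathcal O$. The next lemma shows that they can be bypassed. It uses the familiar estimate for the time that a closed horocycle spends in the cusp.

\begin{lemma}\label{l:path}
For every $k\ge1$ there are an integer $m\ge ck$, an increasing sequence $(x_j)_{j\in\Z}$ with $x_0=0$ and $x_{j+m}=x_j+1$, and points $w_j\in\mathcal O$ such that, with $\eps_j=x_{j+1}-x_j$ and $z_j=x_j+i\eps_j$,
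\[
\eps_{j+1}\simeq\eps_j,\qquad\varrho(w_j,w_{j+1})\le C,\qquad e^{\varrho(z_j,w_j)}\le Ck\eps_j.
\]
\end{lemma}

\begin{proof}
Let $H(z)=e^{\varrho(z,\mathcal O)}$. The standard fundamental domain shows that $1/H(z)\simeq\min\{\sigma_z(v):v\in\Z^2\setminus\{0\}\}$. If $\eps\le1<T$ and $\sigma_{x+i\eps}(q,p)<1/T$ for a nonzero lattice vector, then $1\le|q|<(\eps T)^{-1/2}$ and $|qx-p|<(\eps/T)^{1/2}$. Summing over $q$ gives
\begin{equation}\label{e:cusp}
|\{x\in[0,1]:H(x+i\eps)>T\}|\le C/T.
\end{equation}
Call $x+i\eps$ \emph{bad} if $\eps\le1$ and $k\eps\le H(x+i\eps)^9$. Define
\[
\phi(x)=\sup\{\eps-|x-x'|:x'+i\eps\text{ is bad}\}.
\]
This function is $1$-periodic and $1$-Lipschitz, with values in $[1/k,1]$. Since $x+2i\phi(x)$ is not bad,
\begin{equation}\label{e:good}
H(x+i\phi(x))^9\le Ck\phi(x).
\end{equation}
If $\phi(x)>A/k$, then $H(x+i2^{-n})\ge c(k2^{-n})^{1/9}$ for some $n\ge0$ with $k2^{-n}>A/2$. By \eqref{e:cusp}, the set of such $x\in[0,1]$ has measure at most $CA^{-1/9}$. Choosing a large absolute $A$, we get $\int_0^1dx/\phi\ge ck$.

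Divide $[0,1]$ into intervals $I$ with $1/3\le\int_Idx/\phi\le1/2$, and extend the partition periodically. There are at least $ck$ intervals per period, and $|I|\simeq\phi$ on $I$. Let $z_I=\min I+i|I|$ and $H_I=H(z_I)$, and let $w_I\in\mathcal O$ be nearest to $z_I$. If $I'$ follows $I$, then $H_{I'}\simeq H_I$ and $\varrho(w_I,w_{I'})\le2\log H_I+C$.

Two points of $\mathcal O$ at distance $D$ are joined by a chain in $\mathcal O$ which has at most $Ce^D$ steps of bounded length and stays within $2D+C$ of the first point. To see this, follow the geodesic between them, and replace each excursion into a translate of the horoball $\{\operatorname{Im}z>2\}$ by an arc of its boundary.

Allowing repetitions, we may thus join $w_I$ to $w_{I'}$ in exactly $\lceil CH_I^2\rceil$ steps. Divide $I$ into that many equal parts $[x_j,x_{j+1}]$, and let the $w_j$ run along the chain. Then
\[
\eps_j\simeq|I|H_I^{-2},\qquad\varrho(z_j,z_I)\le2\log H_I+C,\qquad\varrho(z_I,w_j)\le5\log H_I+C.
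\]
Hence $e^{\varrho(z_j,w_j)}/\eps_j\le CH_I^9/|I|\le Ck$ by \eqref{e:good}.
\end{proof}

\subsection{Construction of the examples}
\begin{proposition}\label{p:ex}
For every $k\ge1$ there are a number $a\ge ck$ and a $Ck^3$-quasiconformal homeomorphism $f$ of $\Hei$ such that $f(0)=0$ and
\begin{equation}\label{e:power}
\big|\log d(0,f(p))-a\log d(0,p)\big|\le a/100\qquad\text{for all }p\ne0.
\end{equation}
\end{proposition}

\begin{proof}
We say that a homeomorphism has \emph{local distortion} at most $H$ if near each point it multiplies distances by factors in some interval $[b,Hb]$. Local distortion is submultiplicative and bounds the metric dilatation.

\smallskip
{\sc Step 1: layered cylinders.} Let $\mathcal M\cong T^2\times\R$ be obtained from the contact manifold of covector directions of $T^2$ by unrolling the fibres. Cut it into \emph{layers}, indexed by $j\in\Z$, at the successive lifts of the direction $dy$. We number the layers in the sense in which $dt-x\,dy$ turns as $x$ increases.

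Let $\mathbf g=(g_j)$ be flat metrics on $T^2$ with $g_{j+1}\simeq g_j$ and with no closed geodesic shorter than $1$. Give the $j$-th layer the sub-Riemannian metric of the unit cotangent bundle of $g_j$. That is, motion in the fibre is measured by the $g_j$-angle and is orthogonal to motion along the kernel of the covector, which is measured by $g_j$. Let the \emph{height} run from $j$ to $j+1$ on this layer, linearly in the angle.

The involution $(y,t)\mapsto(-y,-t)$, acting trivially on the $\R$-factor, is an isometry. We denote the quotient by $\mathcal M_{\mathbf g}$. On balls of a fixed radius, $\mathcal M$ is uniformly bi-Lipschitz to the unit cotangent bundle of the Euclidean plane. Near a fixed line, the coordinates in Step 1 of Lemma~\ref{l:wind} identify the involution with that of $\Hei$. By Lemma~\ref{l:orb}, $\mathcal M_{\mathbf g}$ is a $C$-manifold.

With the data of Lemma~\ref{l:path}, put
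\[
g_j=\eps_j^{-3}\sigma_{z_j}=\eps_j^{-2}dy^2+\eps_j^{-4}(dt-x_jdy)^2,\qquad g_j'=\sigma_{w_j}.
\]
Let $D_j=e^{\varrho(z_j,w_j)}$. On the $j$-th layer, passing from $g_j$ to $g_j'$ multiplies the angle element by a factor between $D_j^{-1}$ and $D_j$. It multiplies lengths in $T^2$ by $\eps_j^{3/2}$ times a factor between $D_j^{-1/2}$ and $D_j^{1/2}$. So the identity map $\mathcal M_{\mathbf g}\to\mathcal M_{\mathbf g'}$ has local distortion at most
\begin{equation}\label{e:dist}
C\sup_j(D_j/\eps_j)^{3/2}\le Ck^{3/2}.
\end{equation}

{\sc Step 2: the target.} Let $Z$ be $\Hei\setminus\{0\}$ with its length element divided by $d(0,p)$, and with height $\log d(0,p)$. Dilations show that $Z$ is a $C$-manifold. They also give a height-preserving homeomorphism of $Z$ onto $S^2\times\R$ which is uniformly continuous in both directions.

All layers of $\mathcal M_{\mathbf g'}$ are isometric to layers over the square torus. Since $\varrho(w_j,w_{j+1})\le C$, they are glued by maps of $T^2/\pm\cong S^2$ induced by a fixed finite subset of $\mathrm{SL}_2(\Z)$. Each of these maps preserves orientation, so it is isotopic to the identity of $S^2$. Inserting the isotopies into the layers gives a height-preserving homeomorphism $\mathcal M_{\mathbf g'}\to Z$ with an absolute modulus of continuity in both directions. After a reflection of $S^2$ if necessary, it preserves orientation. Theorem~\ref{t:approx} provides a $C$-bi-Lipschitz map $f_3:\mathcal M_{\mathbf g'}\to Z$ which changes the height by at most $1$.

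\smallskip
{\sc Step 3: the source.} Let $X$ be the quotient of $\Hei$ by the left translations in $\{0\}\times\Z^2$ and by the involution. Left translation by $(1,0,0)$ induces an isometry of $X$ with compact quotient. So $X$ is a $C$-manifold by Lemma~\ref{l:orb}. It consists of isometric copies of $S^2\times[0,1]$ glued by a single map. As in Step 2, there is a $C$-bi-Lipschitz map $f_1:Z\to X$ with
\[
|x(f_1(p))-400\log d(0,p)|\le1.
\]
Let $X'$ be $X$ with its length element divided by $\eps_j$ on the slab $x_j\le x<x_{j+1}$. Since $\eps_{j+1}\simeq\eps_j\le1$, the space $X'$ is a $C$-manifold, and the identity $X\to X'$ has local distortion at most $C$.

Let $h:X'\to\mathcal M_{\mathbf g}$ preserve $(y,t)$ and map $[x_j,x_{j+1}]$ linearly onto the heights $[j,j+1]$. It preserves orientation by our numbering of the layers. The coordinates
\[
\Big(\frac{x-x_j}{\eps_j},\ \frac y{\eps_j},\ \frac{t-x_jy}{\eps_j^2}\Big)
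\]
are given by a left translation and a dilation. They make the metric on the $j$-th slab that of $\Hei$, and they make $g_j$ Euclidean. In these coordinates $h$ is the same map for every $j$, and it commutes with translations in the last two variables. So $h$ and $h^{-1}$ have an absolute modulus of continuity. Theorem~\ref{t:approx} gives a $C$-bi-Lipschitz map $f_2:X'\to\mathcal M_{\mathbf g}$ whose height differs from $mx$ by at most $m+1$.

\smallskip
{\sc Step 4: conclusion.} Let $f$ be the composition
\[
Z\xrightarrow{f_1}X\longrightarrow X'\xrightarrow{f_2}\mathcal M_{\mathbf g}\longrightarrow\mathcal M_{\mathbf g'}\xrightarrow{f_3}Z,
\]
and let $a=400m$. The errors in the height add up to at most $2m+2\le a/100$, which proves \eqref{e:power}. So $f$ extends to a homeomorphism of $\Hei$ with $H_f(0)<\infty$. By \eqref{e:dist}, $H_f\le Ck^{3/2}$ at all other points. Hence $f$ is $Ck^3$-quasiconformal.
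\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The first inequality follows from Proposition~\ref{p:geh} and $\|D_Hf\|^4\le KJ_f$. The second is the Morrey embedding in $\Hei$, see \cite{HK}, applied to the functions $d(f(\cdot),q)$.

For the third we may assume that $K$ is large, since $\alpha(K)\le1$. Apply Proposition~\ref{p:ex} with $Ck^3=K$. The inverse map $g=f^{-1}$ is $K$-quasiconformal, and $d(0,g(q))\simeq d(0,q)^{1/a}$ by \eqref{e:power}. Hence $\alpha(K)\le1/a\le CK^{-1/3}$.
\end{proof}

\section{Applications}\label{s:appl}

\begin{proof}[Proof of Corollary~\ref{c:koebe}]
For large $K$, take the map $f$ of Proposition~\ref{p:ex} with $a\ge cK^{1/3}$, and restrict it to $\Omega=B(0,1)$. By \eqref{e:power},
\[
\log d(f(0),\partial f(\Omega))\ge-a/100.
\]
By Jensen's inequality and \eqref{e:power}, the mean of $\frac14\log J_f$ over $B(0,1/2)$ is at most $a/100-a\log2+C$. Its mean over the rest of $\Omega$ is at most $a/100+C$. Since $|B(0,1/2)|=|\Omega|/16$, we conclude that
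\[
\log c_K\ge\log d(f(0),\partial f(\Omega))-\log a_f(0)\ge\Big(\frac{\log2}{16}-\frac1{50}\Big)a-C\ge\frac a{50}-C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:domains}]
The quasihyperbolic metric is obtained by dividing the length element by the distance to the boundary. With this metric every proper subdomain of $\Hei$ is a $C$-manifold. Given a homeomorphism as in the statement, Theorem~\ref{t:approx} yields a map which is bi-Lipschitz for the quasihyperbolic metrics. Such a map has bounded metric dilatation.

Conversely, let $f:\Omega\to\Omega'$ be quasiconformal. It preserves orientation, by the argument of Section~\ref{ss:heis}. By a result of Soultanis and Williams, stated in \cite[Section 4]{AFW}, there is a homeomorphism $\eta$ of $[0,\infty)$ such that
\[
\frac{d(f(p),f(q))}{d(f(p),\partial\Omega')}\le\eta\Big(\frac{d(p,q)}{d(p,\partial\Omega)}\Big)\qquad\text{whenever }d(p,q)\le\frac{d(p,\partial\Omega)}{10}.
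\]
This gives the uniform continuity of $f$, and the same estimate applies to $f^{-1}$.
\end{proof}

\end{document}
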